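\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[A universal toric Hilbert scheme]{Toric Hilbert schemes of rational normal curves are universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every toric Hilbert scheme is isomorphic to a union of connected components of the toric Hilbert scheme of the rational normal curve of any sufficiently large degree. In particular, the schemes of these curves have isolated points and an unbounded number of connected components. We use this to determine the singularities of toric Hilbert schemes: up to smooth factors, they are exactly those cut out by monomials and differences of monomials. We close by showing that every lattice polytope with an edge longer than an absolute constant has a disconnected toric Hilbert scheme.
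\end{abstract}

\maketitle

\section{Introduction}

Fix a field $k$ and a $d\times n$ integer matrix $A$ whose kernel contains no nonzero vector of $\mathbb N^n$. The columns of $A$ grade a polynomial ring $S$ in $n$ variables over $k$, and they generate a semigroup $\mathbb NA$. A homogeneous ideal $I\subseteq S$ is {\em $A$-graded} if $S/I$ is one-dimensional in each degree of $\mathbb NA$. These ideals are the points of the {\em toric Hilbert scheme} $H_A$. The subject of this paper is the matrix
$$A_N=\begin{pmatrix}1&1&1&\cdots&1\\0&1&2&\cdots&N\end{pmatrix},$$
whose toric ideal defines the rational normal curve in $\mathbb P^N$. We write $H_N$ for its toric Hilbert scheme.

The study of $A$-graded ideals began with Arnold \cite{Arnold} for $d=1$ and Sturmfels \cite{St} in general. The scheme $H_A$ is due to Peeva and Stillman \cite{PS}, and is a special case of the multigraded Hilbert scheme of Haiman and Sturmfels \cite{HS}. It is smooth and irreducible when $A$ has corank at most two \cite{GP}, \cite{PS}. Maclagan and Thomas \cite{MT} showed that the connectedness of $H_A$ is governed by a {\em flip graph} on its monomial ideals. They related this graph to the Baues graph of triangulations, and gave evidence that it can be disconnected.

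Santos \cite{Santos} confirmed this with a toric variety of dimension five, and Liu's theorem on products of simplices \cite{Liu} gives examples among Segre varieties. Both start from a disconnected Baues graph. Such graphs are now known in dimension four \cite{FS}, but there are none in dimensions one and two. Cid-Ruiz \cite{CR} has found disconnected multigraded Hilbert schemes that are not toric. On the local side, Stillman, Sturmfels and Thomas \cite{SST} computed examples in which $H_A$ is not reduced, or in which its coherent component is not normal.

We show that whatever occurs on some toric Hilbert scheme already occurs for rational normal curves. Call a positively multigraded Hilbert scheme {\em thin} if the grading is by a lattice and the Hilbert function takes only the values zero and one. Every $H_A$ is thin. In Section 2 we give a combinatorial criterion for a thin scheme to be open and closed in $H_N$. In Sections 3 and 4 we build a graph that satisfies the criterion, which gives our main result.

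\vspace{.1in}

\noindent{\bf Theorem 4.1.} Let $X$ be a thin Hilbert scheme, for instance the toric Hilbert scheme of any matrix. For all sufficiently large $N$, the scheme $X$ is isomorphic to an open and closed subscheme of $H_N$.

\vspace{.1in}

Taking $X$ to be a point gives a monomial $A_N$-graded ideal with no flips at all, the extreme form of the flip deficiency observed in \cite[\S6]{MT}. Triangulations cannot detect this, since the Baues graph of $A_N$ is the edge graph of a cube.

In Section 5 we determine how much of Murphy's law, in the sense of Vakil \cite{Vakil}, holds for toric Hilbert schemes. An affine scheme is {\em unital} if it is defined by monomials and differences of two monomials.

\vspace{.1in}

\noindent{\bf Theorem 5.1.} Every toric Hilbert scheme is covered by unital open subschemes. Conversely, for every unital scheme $Y$ there is a nonempty open subset $U$ of an affine space such that $Y\times U$ is isomorphic to an open subscheme of $H_N$ for all sufficiently large $N$.

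\vspace{.1in}

In Section 6 we pass from the curve to other toric varieties. The matrix of a lattice polytope $P$ has a column $(1,p)$ for each lattice point $p\in P$.

\vspace{.1in}

\noindent{\bf Theorem 6.1.} For every $c$ there is an $N_0$ such that $H_A$ has at least $c$ connected components in each of the following cases.
\begin{enumerate}
\item $A$ is the matrix of a lattice polytope, of any dimension, with an edge of lattice length at least $N_0$.
\item $A=[\,a\ \ a+1\ \cdots\ a+N\,]$, where $N\geq N_0$ and $a$ is sufficiently large in terms of $N$.
\end{enumerate}

\vspace{.1in}

Thus every projective toric variety of positive dimension has a disconnected toric Hilbert scheme when it is embedded by a high power of an ample line bundle, and the exponent needed is an absolute constant.

\section{A Criterion for Components}

In this section we reduce Theorem~\ref{main} to the construction of a set of monomials. We begin with the definitions.

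Let $Z$ be a finite set of variables, and let $k[Z]$ be graded by a lattice $\Lambda$. We assume that the grading is {\em positive}, so that some homomorphism $\omega:\Lambda\to\mathbb Z$ is positive on the degree of each variable. Let $h:\Lambda\to\{0,1\}$ be supported on degrees of monomials, with $h(0)=1$.

\begin{definition}
The {\em thin Hilbert scheme} $H^h$ represents the functor sending a $k$-algebra $B$ to the set of homogeneous ideals $J\subseteq B[Z]$ such that each $(B[Z]/J)_\lambda$ is locally free of rank $h(\lambda)$.
\end{definition}

Haiman and Sturmfels \cite[\S\S1, 3]{HS} prove that $H^h$ exists and is projective, and that restriction to a suitable finite set of degrees is an isomorphism of Hilbert functors. We use the second fact in the following form, which we call {\em truncation}: for all large $T$, setting $h(\lambda)$ to zero when $\omega(\lambda)>T$ does not change $H^h$.

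The {\em length} of a monomial is its total degree.

\begin{lemma}\label{normal}
Every thin Hilbert scheme is isomorphic to a scheme $H^h$ with the following properties.
\begin{enumerate}
\item The variables have distinct degrees, on which $\omega$ and $h$ equal one.
\item For some $T\geq3$ we have $h(\lambda)=0$ whenever $\omega(\lambda)>T$.
\item There are two variables $w_1,w_2$ whose exponents in a monomial are determined by its degree. At every point $J$ of $H^h$, multiplication by $w_i$ is injective on the quadrics modulo $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the given scheme have variables $y_1,\dots,y_n$ and Hilbert function $h_0$. Substitute for each $y_i$ a product $\iota(y_i)$ of $2\omega(\deg y_i)$ new variables, using disjoint sets for different $i$. Let $Z$ consist of the new variables and two more, $w_1$ and $w_2$. Let $\Lambda$ be the quotient of $\mathbb Z^Z$ by the image of the lattice of relations among the $\deg y_i$. It is torsion-free because $\iota(\mathbb Z^n)$ is a direct summand of $\mathbb Z^Z$. Length defines a homomorphism on $\Lambda$, which we take as the new $\omega$.

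Each monomial of $k[Z]$ is uniquely $\iota(y^u)\rho$, where no $\iota(y_i)$ divides $\rho$. Its degree determines $\rho$ and $\deg y^u$, and we give $h$ the value $h_0(\deg y^u)$ there. An ideal with Hilbert function $h$ has the form $\bigoplus_\rho\iota(J_\rho)\rho$, where each $J_\rho$ has Hilbert function $h_0$. Since $J_1\subseteq J_\rho$, all the $J_\rho$ are equal. Hence extension of ideals is an isomorphism $H^{h_0}\to H^h$. Every variable is one of the monomials $\rho$, and so is every $w_i\rho$. This gives (1) and (3), and truncation gives (2).
\end{proof}

For the rest of this section and the next two, $H^h$ is as in Lemma~\ref{normal}, and $S=k[x_0,\dots,x_N]$ is graded by $A_N$. A monomial of degree $(t,v)$ has length $t$, and we call $v$ its {\em value}.

\begin{definition}\label{host}
A {\em placement} identifies $Z$ with a set of variables of $S$, so that the $A_N$-grading of $k[Z]$ is induced by a homomorphism $\Lambda\to\mathbb Z^2$ which is injective on the degrees of monomials of length at most $T+1$. The images of the $\lambda\neq0$ with $h(\lambda)=1$ are the {\em reserved} degrees. Let $Y$ be the set of the other variables of $S$. A {\em host} is a set $\Sigma$ of monomials in $Y$, closed under taking divisors, with no element in a reserved degree and exactly one in every other degree of $\mathbb NA_N$.
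\end{definition}

Given a host, let $M$ be the ideal generated by the products of a variable of $Y$ with a variable of $Z$, the monomials in $Y$ outside $\Sigma$, and the monomials in $Z$ on whose degrees $h$ vanishes. It contains no variable. In an unreserved degree, the element of $\Sigma$ is the only monomial outside $M$.

\begin{definition}\label{blocked}
Let $m$ be a minimal generator of $M$ of unreserved degree, and let $b\in\Sigma$ have the same degree. A variable $w$ {\em blocks} $m$ if $bw\in\Sigma$ and some variable $\alpha$ dividing $m$ satisfies $\alpha w\in M$ and $\alpha w\neq m$.
\end{definition}

Blocking is a simple way for $m-b$ to fail the S-pair test for flips in \cite[\S2]{MT}. The next theorem shows that it also controls the scheme structure.

\begin{theorem}\label{criterion}
Suppose that every minimal generator of $M$ of reserved degree has length two, and that every other minimal generator is blocked. Then $H^h$ is isomorphic to an open and closed subscheme of $H_N$.
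\end{theorem}

\begin{proof}
Let $X\subseteq H_N$ be the closed subscheme over which the universal ideal contains $M$. The ring $S/M$ is one-dimensional in each unreserved degree. In the reserved degree coming from $\lambda$ it equals $(k[Z]/(M\cap k[Z]))_\lambda$, and this space is killed by $Y$. Hence $J\mapsto J+M$ is an isomorphism from $H^h$ to $X$.

Let $(B,\mathfrak m)$ be the local ring of $H_N$ at a point of $X$, and let $I$ be the ideal at that point. In each degree choose a monomial $b\notin I$. It is a basis of that degree of the universal quotient over $B$, so every monomial $m$ of the same degree equals $c(m)b$ there, for a unique $c(m)\in B$. We have $c(m)\in\mathfrak m$ exactly when $m\in I$. The ideal $\mathfrak a\subseteq B$ of $X$ is generated by the $c(m)$ for the minimal generators $m$ of $M$.

Fix such an $m$, and the chosen monomial $b$ of its degree. We will find variables $\alpha$ and $w$ such that $\alpha$ divides $m$ and
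\begin{equation}\label{three}
\alpha w\in M,\qquad bw\notin I,\qquad (m/\alpha)b'\in I,
\end{equation}
where $b'$ is the chosen monomial in the degree of $\alpha w$. Expanding $mw$ in two ways then gives
$$c(m)\,c(bw)=c(\alpha w)\,c((m/\alpha)b'),$$
so $c(m)\in\mathfrak m\mathfrak a$. By Nakayama's lemma $\mathfrak a=0$, which shows that $X$ is open.

Suppose first that the degree of $m$ is unreserved, and take $\alpha,w$ from Definition~\ref{blocked}. The monomials $m$ and $b$ are coprime, since cancelling a common variable would give two monomials outside $M$ in the same unreserved degree. If $(m/\alpha)b'\notin I$, then $(m/\alpha)b'=bw$. This forces $m/\alpha=w$, which is excluded.

If the degree of $m$ is reserved, then $m=\alpha\beta$ with $\alpha\in Y$. Choose $w\in\{w_1,w_2\}$ different from $\beta$. Then $\alpha w\in M$, and $bw\notin I$ by Lemma~\ref{normal}(3). Suppose that $\beta b'\notin I$. Its degree is reserved, so it lies in $k[Z]$ and has the same $\Lambda$-degree as $bw$. Therefore $w$ divides $b'$. But then $b'/w$ is a variable of $Z$ with the same degree as $\alpha$, which is impossible. So (\ref{three}) holds in both cases.
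\end{proof}

\section{The Skeleton}

In this section we construct a set of monomials that falls short of being a host only in lengths two and three.

We use graphs whose vertices are integers, and we count loops as edges. The edge $uv$ is identified with the monomial $x_ux_v$. A {\em clique} is a monomial all of whose divisors of length two are edges. In particular, every variable is a clique. Translating a graph by $o$ changes a degree $(t,v)$ to $(t,v+to)$, so we may describe each piece of the construction in coordinates centered at zero.

Let $q\geq3$, put $r=q^2$, and set
$$U=\{r-q+1,\dots,r-1\},\qquad V=\{q,2q,\dots,r-q\},$$
$$C=\{v\in\mathbb Z: |v|<r-q,\ q\nmid v\}.$$
Let $K$ be a loopless graph on a subset of $C$ whose cliques of positive length have distinct values, all in $C$. Add to $K$, as isolated vertices, the elements of $C$ that are not such values. Each $v\in C$ is then the value of exactly one clique of $K$, whose length we denote by $\tau(v)$.

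\begin{definition}
The {\em block} of $(q,K)$ is the graph on $[-r,r]$ consisting of
\begin{itemize}
\item loops at the {\em center} $0$ and at the {\em ends} $\pm r$;
\item the complete multipartite graph with parts $\{0\}$, $\{r\}$, $U$, $V$, and its mirror image;
\item the graph $K$, with each of its vertices joined to $0$.
\end{itemize}
\end{definition}

The isolated vertices of the block are the $v\in C$ with $\tau(v)\geq2$. Every other vertex is adjacent to the center.

\begin{lemma}\label{block}
The cliques of a block have distinct degrees. A degree $(t,v)$ with $|v|\leq tr$ is missed if and only if $v\in C$ and $2\leq t<\tau(v)$.
\end{lemma}

\begin{proof}
Let $0\leq v\leq tr$, and write $tr-v=ar+d_1q+d_0$ with $0\leq d_0,d_1<q$. A clique of degree $(t,v)$ on $\{0,r\}\cup U\cup V$ must consist of $x_0^a$, the variable $x_{r-d_1q}$ if $d_1\neq0$, the variable $x_{r-d_0}$ if $d_0\neq0$, and a power of $x_r$. It exists unless $d_0d_1\neq0$ and $a=t-1$, which happens exactly when $v\in C$. The mirror image treats $v\leq0$. For $v\in C$, the clique of $K$ with value $v$, times powers of $x_0$, gives the lengths $t\geq\tau(v)$. The only remaining cliques are the isolated vertices.
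\end{proof}

Our first block carries the scheme $H^h$.

\begin{lemma}\label{small}
There are a block, a placement of $Z$ on isolated vertices of it, and disjoint complete graphs on other isolated vertices, with the following property. After the complete graphs are added, the cliques not involving $Z$ have distinct degrees and miss exactly the reserved degrees.
\end{lemma}

\begin{proof}
We first work in a lattice that contains $\Lambda$ and grows during the construction. To {\em erect a simplex} of size $j\geq2$ on an element $\mu$, adjoin new basis vectors $\epsilon_1,\dots,\epsilon_{j-1}$ and form the set $\{\epsilon_1,\dots,\epsilon_{j-1},\mu-\sum\epsilon_i\}$. Its sum is $\mu$. The sums of its nonempty proper subsets are distinct and lie outside the previous lattice.

Start with one {\em request} $(\omega(\lambda),\lambda)$ for each $\lambda\neq0$ with $h(\lambda)=1$. To serve a request $(t,\lambda)$, erect a red simplex of size $t+1$ on $\lambda$. For every subset $F$ of it and every $i$ with $2\leq i<\min(|F|,t)$, erect a blue simplex of size $i$ on $\sum F$. Each nonempty proper subset $E$ of a blue simplex issues a new request $(|E|,\sum E)$. Since $|E|\leq t-2$, the process ends. Different requests have different second entries, and the nonempty subsets of the red simplices have distinct nonzero sums.

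Consider the finite set consisting of these sums and the degrees of the monomials of $k[Z]$ of length at most $T+1$, including $0$. Choose a homomorphism $\phi$ to $\mathbb Z$ that is injective on this set, and choose $q\geq3$ larger than the absolute values of all the images. The images of the red simplices, as complete graphs, form a graph $K$ as above.

By Lemma~\ref{block}, the block of $(q,K)$ misses the degrees $(i,\phi(\sum F))$ with $F$ red and $2\leq i<|F|$. These correspond bijectively to the blue simplices and the requests of length at least two. The requests of length one give distinct vertices with $\tau=2$, which are therefore isolated. They are the images of the blue vertices and of the degrees of the variables of $Z$. Place $Z$ by $\phi$, and add the images of the blue simplices. Their cliques fill the missed degrees other than those of the initial requests.
\end{proof}

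We call this graph the {\em small block}. It does not depend on $N$. Note that if a monomial of $k[Z]$ of length at most $T+1$ has degree $\lambda$ with $h(\lambda)=0$, then $\tau(\phi(\lambda))=1$.

We next define the {\em large block}. Let $p$ be a large integer, and put
$$\ell=p^3,\qquad I_i=\{v\in\mathbb Z:|v-i\ell|<\ell/2\}\quad\text{for }|i|\leq20.$$
From now on $q$ is the least multiple of $p$ with $q^2-q\geq41\ell/2$, so that $r=41\ell/2+O(p^{5/2})$. Let $K$ be the complete multipartite graph with parts
$$\begin{array}{ll}
\{1,\dots,p-4\},&\{1+jp:0<j<p\},\\[2pt]
\{1+jp^2:0<|j|<p/2-1\},\quad&\{1+jp^3:0<|j|\leq20\}.
\end{array}$$
A clique of positive length has value $d_1+d_2p+d_3p^2+d_4p^3$ with $0<d_1<p$. Here $d_2,d_3,d_4$ are the indices $j$ used in the last three parts, or zero if a part is not used. The value determines these digits, and they determine the clique. The value lies in $I_{d_4}$ and is not divisible by $p$, so it lies in $C$. With $O(p^2)$ exceptions, $\tau$ equals three on $I_0$ and four on the other $I_i$. It never equals four on $I_0$.

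\begin{definition}
The {\em skeleton} $G_0$ is the graph on $\{0,\dots,N\}$ formed, from left to right, by the small block, thirty large blocks, and a path through the remaining integers with a loop at each vertex. Consecutive pieces share an end, and $p$ is as large as possible. A {\em hole} is a degree missed by one of the large blocks.
\end{definition}

All asymptotic notation refers to $N\to\infty$ with $h$ fixed. We have $N=60r+O(p^{5/2})$, and the construction gives the following properties.

\begin{enumerate}
\item[(S1)] The cliques of $G_0$ not involving $Z$ have distinct degrees. They miss exactly the reserved degrees and the holes.
\item[(S2)] In the coordinates of a large block, its holes are all but $O(p^2)$ of the degrees $(2,v)$ with $v\in\bigcup_iI_i$ and $(3,v)$ with $v\in\bigcup_{i\neq0}I_i$.
\item[(S3)] All but $O(p^{5/2})$ vertices are isolated. All but $O(p^{5/2})$ edges join $U$ to $V$, or $-U$ to $-V$, in a large block. The endpoints of every edge differ by at most $r$.
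\item[(S4)] Let $b$ be a clique of degree $(t,v)$ with $t\geq2$, where $v/t$ lies to the right of the small block. Then $bx_w$ is a clique for some looped vertex $w$ with $|w-v/t|\leq r$.
\end{enumerate}

\section{Universality of the Rational Normal Curve}

This section is devoted to the following theorem.

\begin{theorem}\label{main}
Let $X$ be a thin Hilbert scheme, for instance the toric Hilbert scheme of any matrix. For all sufficiently large $N$, the scheme $X$ is isomorphic to an open and closed subscheme of $H_N$.
\end{theorem}

We will add edges to $G_0$, always preserving the condition
\begin{enumerate}
\item[$(*)$] the degree of each added edge is a hole, and no hole is the degree of two cliques.
\end{enumerate}
A hole is {\em covered} if it is the degree of a clique. After setting up a supply of small graphs called tiles, we take three steps:
\begin{enumerate}
\item We attach guards to a sparse set of edges (Lemma~\ref{guards}).
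\item We cover all the remaining holes with tiles and triangles (Lemma~\ref{cover}).
\item We check that the resulting host satisfies Theorem~\ref{criterion} (Lemma~\ref{rigid}).
\end{enumerate}
The second step follows the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, in which flexible pieces set aside in advance turn an approximate covering into an exact one.

The tiles are defined separately in each large block, in its centered coordinates. For integers $c,e$, the {\em light tile} $(c;e)$ consists of a loop at the {\em hub} $\eta=c-e$ and an edge from $\eta$ to the {\em pivot} $y=2e-c$. Its cliques $x_yx_\eta$ and $x_yx_\eta^2$ cover $(2,e)$ and $(3,c)$. The {\em heavy tile} $(c;e,e')$ is the triangle on the two hubs $c-e$, $c-e'$ and the pivot $e+e'-c$. Its cliques through the pivot cover $(2,e)$, $(2,e')$ and $(3,c)$. The loop of a light tile, or the edge between the hubs of a heavy tile, is its {\em base}. Adding the same integer to all entries of a tile does not change the base.

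Put $W=\lfloor p^{2.7}\rfloor$ and $L=\lfloor p^{2.9}\rfloor$. For $|i|\leq20$ and $0\leq j<\lfloor(\ell-1)/(L+W)\rfloor$, we will choose $c_{ij}$ and $e_{ij}$ among the $W$ integers starting at $\min I_i+j(L+W)$. For a given $j$ and $0\leq s<L$, abbreviate $c_i=c_{ij}+s$ and $e_i=e_{ij}+s$. As $j$ and $s$ vary, the $c_i$ are distinct and fill all but $o(\ell)$ of $I_i$, and so do the $e_i$.

The {\em ordinary} tiles are the $(c_i;e_i)$ with $i\neq0$. For $f\in\{-1,0,1\}$ and $a=17+2f$, a {\em switch of type $f$} is the exchange
$$(c_a;e_a),\ (c_{a+1};e_{a+1})\quad\longleftrightarrow\quad(c_a;e_{a+1},e_f),\ (c_{a+1};e_a).$$
We {\em throw} it by passing from left to right, and {\em reset} it by passing back. The right side covers the same degrees as the left, together with $(2,e_f)$. Up to errors of $O(W)$, the tiles are located as follows.
$$\begin{array}{c|c|c|c}
\text{tile}&\text{hubs}&\text{value of base}&\text{pivot in}\\ \hline
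(c_i;e_i),\ i\neq0&0&0&I_i\\
(c_{a+1};e_a)&\ell&2\ell&I_{a-1}\\
(c_a;e_{a+1},e_f)&-\ell,\ (17+f)\ell&(16+f)\ell&I_{f+1}
\end{array}$$

There are $O(p^{0.1})$ hubs, and they are distinct nonzero linear forms in the $c_{ij}$ and $e_{ij}$. The same is true of the values of the bases. Choose the $c_{ij}$ and $e_{ij}$ independently and uniformly at random. By (S2) and (S3), with probability $1-O(p^{0.1}p^{5/2}/W)=1-o(1)$, the hubs are distinct isolated vertices of $G_0$ and the degrees of the bases are distinct holes. We fix such a choice. Then:
\begin{enumerate}
\item[(T1)] Each hub lies on just one base, and the pivots of its tiles are $L$ consecutive integers.
\item[(T2)] The pivot of a tile is at distance at least $\ell/3$ from its hubs.
\item[(T3)] Each integer is the pivot of a bounded number of tiles.
\end{enumerate}

Add all the bases to $G_0$. Next, consider each uncovered hole of length two whose value is a sum of two hubs, possibly equal, of the same block. Cover it by an edge between two isolated vertices of that block. This is possible by (S3), since there are $O(p^{0.2})$ such holes. The resulting graph $G_1$ satisfies $(*)$, as its only new cliques of length three are cubes of distinct hubs.

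An edge from $U$ to $V$ in a large block is {\em safe} if its value is neither a sum of two elements of $U$, nor the sum of a non-isolated vertex of $G_1$ with $0$ or $r$. We define safe edges from $-U$ to $-V$ symmetrically. All other edges of $G_1$ are {\em exposed}. By (S3) there are $O(p^{5/2})$ exposed edges.

To {\em guard} an edge $uv$, where $u=v$ is allowed, we choose three isolated vertices $z_1,z_2,z_3$, join them to each other, and join $z_1$ and $z_2$ to both $u$ and $v$.

\begin{lemma}\label{guards}
All exposed edges can be guarded, preserving $(*)$, so that the following hold for each of them.
\begin{enumerate}
\item The three guards lie in large blocks, on the same side of $u$ and $v$, at distance more than $10r$ from both.
\item The degrees of $x_ux_vx_{z_1}$, $x_ux_{z_1}x_{z_2}$, $x_vx_{z_1}x_{z_2}$ and $x_{z_1}x_{z_2}x_{z_3}$ are holes.
\item Distinct monomials of length at most three in $x_u,x_v,x_{z_1},x_{z_2},x_{z_3}$ have distinct degrees.
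\end{enumerate}
\end{lemma}

\begin{proof}
We treat the edges one at a time. Throughout, there are $o(\ell)$ non-isolated vertices and $o(\ell)$ covered holes.

Translate the coordinates so that the centers of the large blocks are multiples of $2r$ and $|u|,|v|\leq r$. This is also possible for edges of the small block and the path, because these pieces are shorter than $2r$. Assume that the origin is not to the right of the midpoint of the skeleton. In the other case, change the signs of the $j_i$ below.

Put $\mu=(u+v)/2$ and $\delta=|u-v|/2$, so that $\delta\leq r/2$ and $|\mu|\leq r-\delta$. Let $z_i=y_i+4rj_i$, where the integers $y_i$ with $|y_i+\mu/3|<r/6$ and $j_i\in\{4,5,6\}$ are chosen independently and uniformly. Then (1) holds. The inequalities on $\mu$ and $\delta$ show that all the numbers
$$y_i+u,\quad y_i+v,\quad y_i+y_{i'},\quad y_1+y_2+u,\quad y_1+y_2+v$$
lie in $(-r,r)$.

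The degrees we need all lie in the range of the large blocks. In that range, with $o(\ell)$ exceptions, $(2,x)$ is a hole if $x$ lies in $(-r,r)$ modulo $4r$, and $(3,x)$ is a hole if $x$ lies in $(-r,r)\setminus I_0$ modulo $6r$. So the degrees of the new edges are holes with probability $1-o(1)$.

Each of the four values in (2) lies in $I_0$ modulo $2r$ with probability at most $3\ell/r+o(1)=6/41+o(1)$. This event depends only on the $y_i$. Suppose that it occurs for none of the four. As $j_i$ varies, $4rj_i$ runs over the multiples of $2r$ modulo $6r$. Hence some $j_1$ puts the first value in $[-r,r]$ modulo $6r$. Then some $j_2$ does so for the second and third values together, and some $j_3$ for the fourth. Thus (2) holds with probability at least $\frac1{27}\cdot\frac{17}{41}-o(1)$.

Finally, each of the following events has probability $o(1)$: some $z_i$ is not isolated; two guards coincide; (3) fails; a monomial in (3) involving a guard has the degree of a covered hole. So a suitable choice exists.
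\end{proof}

Let $G_2$ be the guarded graph. A tile is {\em admissible} if its pivot is a vertex of its block that is isolated in $G_2$, and the degrees it covers are holes not covered in $G_2$. A switch is admissible if its four tiles are. By (S2), (S3) and (T3), only $o(\ell)$ tiles are not admissible.

To {\em lay} an admissible tile is to add the edges from its pivot to its hubs, and to {\em lift} it is to remove them. Several tiles may share a pivot. By (T1), this creates no cliques beyond those of the individual tiles.

\begin{lemma}\label{cover}
By laying admissible tiles and adding vertex-disjoint triangles to $G_2$, one can obtain a graph $G$ that satisfies $(*)$ and covers every hole. The vertices of each added triangle lie in one large block, are isolated in $G_2$, differ pairwise by more than $L$, and do not form an arithmetic progression.
\end{lemma}

\begin{proof}
By (T1), two vertices of such a triangle are never adjacent to the same hub. So whichever tiles are laid, the triangle contributes only itself and its three edges as new cliques.

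We work in one large block. Lay all admissible ordinary tiles, and throw all admissible switches of type $0$. By (S2), only $o(\ell)$ holes remain uncovered. There are three ways to {\em release} a covered hole.
\begin{enumerate}
\item[(R1)] For $(2,e)$ with $e\in I_0$, reset the switch covering it. Nothing else is uncovered.
\item[(R2)] For $(2,e)$ with $e\in I_i$ and $0<|i|\leq14$, lift the ordinary tile covering it. This also uncovers one hole $(3,c')$ with $|c'-e|<W$.
\item[(R3)] For $(3,c)$ with $c\in I_{\pm1}$, lift the ordinary tile $(c;e)$ and throw the switch of type $\pm1$ that covers $(2,e)$. Nothing else is uncovered.
\end{enumerate}
Each rule applies to all but $o(\ell)$ values in its range. This remains true after any $o(\ell)$ releases.

If $e_1+e_2+e_3=2c$, then the triangle with vertices $c-e_1$, $c-e_2$, $c-e_3$ covers $(3,c)$ and the three degrees $(2,e_i)$. We use such a triangle in two ways.
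\begin{enumerate}
\item[(a)] Suppose $(2,e_3)$ is an uncovered hole. Choose $c\in I_1$ if $e_3\geq0$, and $c\in I_{-1}$ otherwise. Choose $e_1$ within $\ell/40$ of $c-e_3/2$. Release $(3,c)$, $(2,e_1)$ and $(2,e_2)$, and add the triangle.
\item[(b)] Suppose $(3,c)$ is an uncovered hole. Choose $e_1$ and $e_2$ within $\ell/40$ of $2c/3$. Release the three degrees $(2,e_i)$, and add the triangle.
\end{enumerate}
In both cases the vertices lie in the block, and each released $e_i$ satisfies $|e_i|<14\ell$.

There are at least a constant times $\ell^2$ choices for the two parameters. We require that the release rules apply, that the vertices have the properties in the lemma, and that they lie on no earlier triangle. In (a) we also require $|c-e_1|,|c-e_2|>W$, so that the three releases involve different tiles. As long as only $o(\ell)$ triangles have been added, each requirement asks a nonconstant affine function of the parameters to avoid $o(\ell)$ values. So a valid choice exists.

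First apply (a) to all uncovered holes of length two. Only holes of length three remain, and we treat these by (b) in rounds. Covering $(3,c)$ uncovers at most three holes $(3,c')$, each with
$$|c'|\leq 2|c|/3+\ell/20+W\leq 2|c|/3+\ell/10.$$
Initially $|c|<41\ell/2$, so after eleven rounds $|c|\leq3\ell/5$. In the twelfth round all the $e_i$ lie in $I_0$, so only (R1) is used and nothing is left uncovered. The number of rounds is bounded, and hence the total number of triangles is indeed $o(\ell)$.
\end{proof}

Let $\Sigma$ consist of the cliques of $G_0$ not involving $Z$, together with the cliques of $G$ whose degrees are holes. Its elements of length two are exactly the edges of $G$. It is therefore closed under taking divisors, and by (S1) and Lemma~\ref{cover} it is a host.

\begin{lemma}\label{rigid}
The host $\Sigma$ satisfies the hypotheses of Theorem~\ref{criterion}.
\end{lemma}

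\begin{proof}
Let $m$ be a minimal generator of $M$. When its degree is unreserved, let $b$ be the element of $\Sigma$ of that degree.

Suppose first that $m\in k[Z]$. Then its degree is unreserved. By the note after Lemma~\ref{small}, $b$ has the form $x_vx_0^{t-1}$ in the coordinates of the small block. The center of that block is not adjacent to $Z$, so it blocks $m$.

Suppose next that $m\notin k[Z]$ has length $t\geq3$. Then $m$ is a clique of $G$ but not of $G_0$, and its degree is not a hole. If $m$ involves no guard, its vertices lie in one large block and are isolated in $G_0$. So its degree is unreserved and $b$ is a clique of that block. The center of the block is adjacent to no vertex of $m$, and so it blocks $m$.

If instead $m$ involves a guard $z$ of an edge $uv$, then its vertices are among $u$, $v$ and the guards of this edge. Some divisor of length $t-1$ involves $z$ and lies in $\Sigma$, so $t\leq4$. By Lemma~\ref{guards}(1), the average of the $t$ vertices of $m$ is at distance more than $(10r-3r)/4>r$ from both $u$ and $v$, and lies to the right of the small block. So the degree of $m$ is unreserved, and (S4) gives a looped vertex $w\neq u,v$ with $bx_w\in\Sigma$. Since $w$ is not adjacent to $z$, the variable $x_w$ blocks $m$.

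It remains to consider $m=x_\alpha x_\beta\notin k[Z]$ of unreserved degree. Now $b$ is an edge, $\alpha\beta$ is not an edge, and neither $\alpha$ nor $\beta$ is an endpoint of $b$. If $bx_w\in\Sigma$, then $x_w$ blocks $m$ unless one of the following holds:
\begin{enumerate}
\item[(i)] $\alpha$ and $\beta$ are both different from $w$ and adjacent to it;
\item[(ii)] $\alpha=\beta=w$;
\item[(iii)] $w$ has a loop and $w\in\{\alpha,\beta\}$.
\end{enumerate}
There are four kinds of edges $b$. In the first three cases the vertex $w$ that we choose has no loop or is an endpoint of $b$, so (iii) cannot occur.

{\em Case 1: $b$ is exposed or involves a guard.} By Lemma~\ref{guards}(2) we may take $w$ to be one of the three guards concerned. Then (i) and (ii) contradict Lemma~\ref{guards}(3).

{\em Case 2: $b$ lies on an added triangle.} Let $w$ be the third vertex. Its neighbors off the triangle are hubs. The degree of $b$ was not covered in $G_1$, so its value is not a sum of two hubs of the block. This excludes (i). The triangle is not an arithmetic progression, which excludes (ii).

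{\em Case 3: $b$ joins the pivot $y$ of a tile to a hub $\eta$.} Let $w=\eta$ if the tile is light, and let $w$ be the other hub if it is heavy. Again $y+\eta$ is not a sum of two hubs, which excludes (ii). In (i), each of $\alpha,\beta$ is a pivot for $w$ or a guard of the base. If either is a guard, then $\alpha+\beta\neq y+\eta$ by Lemma~\ref{guards}(1). If both are pivots, then $|\eta-y|=|\alpha+\beta-2y|<2L$ by (T1), which contradicts (T2).

{\em Case 4: $b$ is safe.} By symmetry assume that it joins $U$ to $V$, and use the coordinates of its block. Both $bx_0$ and $bx_r$ lie in $\Sigma$. Suppose that neither $x_0$ nor $x_r$ blocks $m$. If $\alpha$ is one of the vertices $0,r$, then $\beta$ must be adjacent to the other. So $\beta$ is either non-isolated in $G_1$, which safety excludes, or a guard of an edge at $0$ or $r$, which is too far away. The same holds with $\alpha$ and $\beta$ exchanged.

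Otherwise $\alpha$ and $\beta$ are adjacent to both $0$ and $r$. The guards of the edge from $0$ to $r$ are too far away, so $\alpha,\beta\in U\cup V$. They are not adjacent, and by safety they are not both in $U$. So both lie in $V$. But then $q$ divides $\alpha+\beta$, while it does not divide the value of $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $X=H^h$ as in Lemma~\ref{normal}. For all sufficiently large $N$, Lemmas~\ref{small}, \ref{guards} and \ref{cover} give a placement and a host. By Lemma~\ref{rigid}, Theorem~\ref{criterion} applies to them.
\end{proof}

\begin{corollary}\label{many}
For all sufficiently large $N$, the scheme $H_N$ has a reduced isolated point, and the flip graph of $A_N$ has an isolated vertex. The number of connected components of $H_N$ tends to infinity with $N$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} to $X=\operatorname{Spec}k$, the thin scheme with no variables. The resulting point is a monomial ideal. It has no flips, since a flip gives a curve in $H_N$ \cite[\S3]{MT}. The toric ideal is not a monomial ideal, so $H_N$ is disconnected.

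The toric Hilbert scheme of a block diagonal matrix is the product of the schemes of its blocks. Indeed, a quotient ring with the required Hilbert function is the image of the tensor product of the subrings generated by the blocks of variables, and the ranks agree in each degree. So for every $j$ there is a toric Hilbert scheme with at least $2^j$ connected components. Now apply Theorem~\ref{main} again.
\end{proof}

\section{Singularities of Toric Hilbert Schemes}

In this section we use Theorem~\ref{main} to describe the local structure of toric Hilbert schemes up to smooth factors.

\begin{theorem}\label{murphy}
Every toric Hilbert scheme is covered by unital open subschemes. Conversely, for every unital scheme $Y$ there is a nonempty open subset $U$ of an affine space such that $Y\times U$ is isomorphic to an open subscheme of $H_N$ for all sufficiently large $N$.
\end{theorem}

The first statement is known. It comes from the quadratic equations of Sturmfels \cite{St}, which Maclagan showed to define $H_A$ as a scheme (see \cite{SST}). We recall them for an arbitrary thin scheme.

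\begin{lemma}\label{equations}
Suppose that $h$ has finite support. For each $\lambda$ with $h(\lambda)=1$, take a projective space with coordinates $\xi_m$ indexed by the monomials $m$ of degree $\lambda$. In the product of these spaces, $H^h$ is defined by the following equations, where $\rho$ is a monomial and $h(\deg\rho m)=1$:
$$\begin{array}{ll}
\xi_m\xi_{\rho m'}=\xi_{m'}\xi_{\rho m}&\text{if }\deg m=\deg m'\text{ and }h(\deg m)=1,\\[2pt]
\xi_{\rho m}=0&\text{if }h(\deg m)=0.
\end{array}$$
\end{lemma}

\begin{proof}
A point of the projective space for $\lambda$ is a rank one quotient in degree $\lambda$. Its kernel is locally spanned by the elements $\xi_{m'}m-\xi_mm'$. Where $h$ vanishes, the kernel is the whole graded piece. The equations say that the sum of these kernels is an ideal.
\end{proof}

For the converse we break each equation of $Y$ into single multiplications, as in the constructions of von Staudt and Mn\"ev used in \cite{Vakil}. Each multiplication is then carried out by a lattice triangle.

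\begin{proof}[Proof of Theorem~\ref{murphy}]
The first statement follows from truncation and Lemma~\ref{equations}. For the second, by Theorem~\ref{main} it is enough to find $Y\times U$ as an open subscheme of a thin scheme. A monomial equation $x^\alpha=0$ is equivalent to $x^\alpha y=x^\alpha$ on the open set $y\neq1$, where $y$ is a new variable. So we may assume that all equations of $Y$ have the form $x^\alpha=x^\beta$.

Introduce letters $a_i,b_i,c_i$ for each variable $x_i$, and three further letters $f,g,g'$ for each equation. Associate to the equation the two words
$$g\,a^\alpha f\,b^\alpha c^\alpha g'\qquad\text{and}\qquad g'a^\beta f\,b^\beta c^\beta g,$$
where $a^\alpha$ lists each $a_i$ exactly $\alpha_i$ times. Let $\mathcal L$ be the lattice with basis the letters other than the $c_i$. Each basis letter is its own {\em weight}, the letter $c_i$ has weight $-a_i-b_i$, and the weight of a word is the sum over its letters.

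Let $E\subset\mathcal L$ be the set of weights of the letters and of the nonempty prefixes of our words. These vectors are primitive, and no two are opposite. They are distinct, except that a prefix of length one is a letter, and the two words of an equation both have weight $g+g'$. To see this, note that the coefficients of $g$ and $g'$ identify the word containing a proper prefix, and the coefficients of $f$, the $b_i$ and the $a_i$ then determine its length.

Consider the segments $\{0,e\}$ for $e\in E$, and a triangle $\{0,e,e+e'\}$ for each prefix of weight $e$ followed by a letter of weight $e'$. Here $e,e'$ are part of a basis of $\mathcal L$, since $e'$ is primitive and the first letter of the word has coefficient one in $e$ and zero in $e'$. So each of these sets $F$ is the set of all lattice points of its convex hull. Choose a linear map $\pi:\mathcal L\to\mathbb Z^s$ whose coordinates include a basis of the dual lattice, the negatives of that basis, and enough other forms that
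$$F=\{v\in\mathcal L:\pi(v)\geq\min\pi(F)\}$$
for every $F$. The minimum and the inequality are taken coordinatewise.

Grade $k[y_1,\dots,y_s]$ by $\mathbb Z^s/\pi(\mathcal L)$. This group is a lattice, and the grading is positive because $\pi(\mathcal L)\cap\mathbb N^s=\{0\}$. The monomials $y^{\pi(v)-\min\pi(F)}$ with $v\in F$ are all the monomials of one degree $\lambda_F$. Let $h$ equal one on the degrees of their divisors, and zero elsewhere.

Let $h(\lambda)=1$. After their greatest common divisor is removed, the monomials of degree $\lambda$ become either the single monomial $1$ or the monomials of some degree $\lambda_F$. In the second case the equations of Lemma~\ref{equations} identify the factors for $\lambda$ and $\lambda_F$. So $H^h$ lies in a product with one $\mathbb P^1$ for each segment and one $\mathbb P^2$ for each triangle. The remaining equations say that the coordinates of a triangle, restricted to a side, are proportional to the coordinates of that side.

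Pass to the open set where, for each segment $\{0,e\}$, the coordinate of the point $0$ is nonzero. Write the coordinates of that segment as $(1:z_e)$. The coordinates $(\theta_0:\theta_1:\theta_2)$ of the triangle $\{0,e,e+e'\}$ satisfy
$$\theta_1=z_e\theta_0,\qquad\theta_2=z_{e'}\theta_1,\qquad\theta_2=z_{e+e'}\theta_0.$$
Hence $\theta_0$ is a unit, and the open set is the affine scheme with equations $z_{e+e'}=z_ez_{e'}$. Eliminate the coordinates of the prefixes of length at least two. For each equation of $Y$ there remains the single equation
$$z_fz_gz_{g'}(x^\alpha-x^\beta)=0,\qquad\text{where }x_i=z_{a_i}z_{b_i}z_{c_i}.$$
Inverting the coordinates of all letters except the $a_i$ gives the product of $Y$ with a torus.
\end{proof}

For example, every singularity of an affine semigroup ring or of a monomial ideal occurs on $H_N$ for large $N$, up to a smooth factor.

\section{Connection to Other Toric Varieties}

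We finish by showing that disconnectedness spreads from the rational normal curve to many other matrices.

\begin{theorem}\label{others}
For every $c$ there is an $N_0$ such that $H_A$ has at least $c$ connected components in each of the following cases.
\begin{enumerate}
\item $A$ is the matrix of a lattice polytope, of any dimension, with an edge of lattice length at least $N_0$.
\item $A=[\,a\ \ a+1\ \cdots\ a+N\,]$, where $N\geq N_0$ and $a$ is sufficiently large in terms of $N$.
\end{enumerate}
\end{theorem}

In both cases we find a morphism $H_A\to H_N$ with a section. We use the following observation. Let $R$ be the quotient ring at a $B$-valued point of a toric Hilbert scheme $H_F$, and let $E\subseteq\mathbb NF$ satisfy $E+\mathbb NF\subseteq E$. Then $R_E=\bigoplus_{\lambda\in E}R_\lambda$ is an ideal. The quotient $R/R_E$ is locally free of rank one in the degrees of $\mathbb NF\setminus E$, and is zero in all others.

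\begin{lemma}\label{face}
Let $F$ consist of the columns of $A$ on a face of the cone spanned by $A$. Then there is a morphism $H_A\to H_F$ with a section.
\end{lemma}

\begin{proof}
Write $x$ for the variables of $F$ and $y$ for the others. A monomial whose degree lies in $\mathbb NF$ involves only $x$. So $I\mapsto I\cap B[x]$ defines a morphism $H_A\to H_F$.

Fix a term order on the monomials in $y$. For such a monomial $m$, let $E_m$ be the set of $\lambda\in\mathbb NF$ with $\lambda+\deg m\in\mathbb NF+\deg m'$ for some $m'\prec m$. Then $E_m+\mathbb NF\subseteq E_m$, and $E_m\subseteq E_{my_i}$ for each $i$. Hence, for $R$ as above,
$$\bigoplus_m m\cdot R/R_{E_m}$$
is a quotient ring of $R[y]$. Every degree in $\mathbb NA$ equals $\lambda+\deg m$ with $\lambda\in\mathbb NF\setminus E_m$ for exactly one pair $(\lambda,m)$, namely the one with $m$ least. So this ring is a point of $H_A$. Since $E_1$ is empty, it restricts to $R$.
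\end{proof}

\begin{proof}[Proof of Theorem~\ref{others}]
By Corollary~\ref{many}, there is an $N_0$ such that $H_N$ has at least $c$ connected components for all $N\geq N_0$. The lattice points on an edge of length $N$ satisfy the same linear relations as the columns of $A_N$. So (1) follows from Lemma~\ref{face}.

In (2), a monomial of $A_N$-degree $(t,v)$ has $A$-degree $at+v$. Let $E$ be the set of $(t,v)\in\mathbb NA_N$ such that $at+v=at'+v'$ for some $(t',v')\in\mathbb NA_N$ with $t'<t$. Then $R\mapsto R/R_E$ is a morphism $H_N\to H_A$. Choose $T$ so that truncation at length $T$ does not change $H_N$, and let $a>TN$. No element of $\mathbb NA_N$ with $t\leq T$ shares its $A$-degree with another element. So restricting an $A$-graded ideal to lengths at most $T$ gives a morphism $H_A\to H_N$, of which the first morphism is a section.
\end{proof}

\begin{remark}
The constructions do not depend on the field $k$. We have not estimated the least $N$ for which $H_N$ is disconnected, and the value that the proof gives is very large. The method also needs many variables, so it does not decide whether toric Hilbert schemes of corank three are connected.
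\end{remark}

\begin{thebibliography}{99}

\bibitem{Arnold} V. I. Arnold, {\em $A$-graded algebras and continued fractions}, Comm. Pure Appl. Math. {\bf 42} (1989), 993--1000.

\bibitem{CR} Y. Cid-Ruiz, {\em Disconnected multigraded Hilbert schemes on $\mathbb P^2\times\mathbb P^1$}, arXiv:2608.07704.

\bibitem{FS} O. Fujino and H. Sato, {\em A disconnected flip graph for $31$ points in $\mathbb R^4$ via toric fivefolds}, arXiv:2612.36749.

\bibitem{GP} V. Gasharov and I. Peeva, {\em Deformations of codimension $2$ toric varieties}, Compositio Math. {\bf 123} (2000), 225--241.

\bibitem{HS} M. Haiman and B. Sturmfels, {\em Multigraded Hilbert schemes}, J. Algebraic Geom. {\bf 13} (2004), 725--769.

\bibitem{Liu} G. Liu, {\em A zonotope and a product of two simplices with disconnected flip graphs}, Discrete Comput. Geom. {\bf 59} (2018), 810--842.

\bibitem{MT} D. Maclagan and R. R. Thomas, {\em Combinatorics of the toric Hilbert scheme}, Discrete Comput. Geom. {\bf 27} (2002), 249--272.

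\bibitem{PS} I. Peeva and M. Stillman, {\em Toric Hilbert schemes}, Duke Math. J. {\bf 111} (2002), 419--449.

\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, {\em A Dirac-type theorem for $3$-uniform hypergraphs}, Combin. Probab. Comput. {\bf 15} (2006), 229--251.

\bibitem{Santos} F. Santos, {\em Non-connected toric Hilbert schemes}, Math. Ann. {\bf 332} (2005), 645--665.

\bibitem{SST} M. Stillman, B. Sturmfels and R. R. Thomas, {\em Algorithms for the toric Hilbert scheme}, in Computations in Algebraic Geometry with Macaulay 2, Springer, 2002; arXiv:math/0010130.

\bibitem{St} B. Sturmfels, {\em The geometry of $A$-graded algebras}, arXiv:alg-geom/9410032.

\bibitem{Vakil} R. Vakil, {\em Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. {\bf 164} (2006), 569--590.

\end{thebibliography}

\end{document}
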